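# Schmidt's conjecture on normality with respect to matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove W. M. Schmidt's 1964 conjecture on normality with respect to matrices in every dimension. If two ergodic almost integer $d\times d$ matrices have no common positive power, then the vectors that are normal for one and not for the other form a set of Hausdorff dimension $d$. We also determine exactly when a vector can be normal for all matrices in one family and for none in another, and we prove the same criterion for endomorphisms of solenoids.

## 1. Introduction

A matrix $T\in GL_d(\mathbb Q)$ is *ergodic* if no eigenvalue is a root of unity. It is *almost integer* if all its eigenvalues are algebraic integers. Let $\mathcal N(T)$ be the set of *$T$-normal* vectors: those $x\in\mathbb R^d$ for which $(T^nx)_{n\ge1}$ is uniformly distributed modulo $\mathbb Z^d$.

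For ergodic almost integer matrices, Schmidt [13] proved that $\mathcal N(S)=\mathcal N(T)$ if $S^p=T^q$ for some integers $p,q\ge1$. He conjectured that otherwise $\mathcal N(S)\not\subseteq\mathcal N(T)$.

### Previous results

- For $d=1$ this is the Cassels–Schmidt theorem [4, 11]. Schmidt [12] extended it to arbitrary families of bases, and Pollington [9] obtained full Hausdorff dimension.
- Schmidt [13] proved the conjecture for commuting matrices under an expansion hypothesis. Brown and Moran [1] proved it for all commuting matrices.
- Brown, Moran and Pollington [3] proved it for $d=2$.
- Lytle and Maier [8] treated toral maps whose non-expanding directions together span $\mathbb R^d$. Einsiedler and Maier [6] treated totally irreducible automorphisms with different weak stable subspaces. Their main theorems even give non-dense $T$-orbits, a stronger conclusion that we do not pursue.
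- Hochman has a Host-type theorem for non-commuting maps. It assumes irreducibility, an expansion condition, and multiplicative independence of the eigenvalues of the two maps; see [7, §1.4].

To my knowledge the conjecture was open in every dimension $d\ge3$. The results above do not cover, for example, two non-commuting expanding $3\times3$ integer matrices with the same characteristic polynomial.

### New results

**Theorem A.** *Let $S,T$ be ergodic almost integer $d\times d$ matrices with $S^p\ne T^q$ for all $p,q\ge1$. Then $\mathcal N(S)\setminus\mathcal N(T)$ has Hausdorff dimension $d$ in every nonempty open subset of $\mathbb R^d$.*

Say that a nonzero row vector $a\in\mathbb Q^d$ is *shared* by $S$ and $T$ if there are $p,q\ge1$ such that
$$aS^{pn}=aT^{qn}\qquad\text{for all }n\ge0 .$$
Theorem A is the case of singletons in the following result.

**Theorem B.** *Let $\mathcal S,\mathcal T$ be nonempty sets of ergodic almost integer $d\times d$ matrices, and put*
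$$Z=\bigcap_{S\in\mathcal S}\mathcal N(S)\setminus\bigcup_{T\in\mathcal T}\mathcal N(T).$$
*The following are equivalent.*

- **(a)** *$Z$ is nonempty.*
- **(b)** *$Z$ has Hausdorff dimension $d$ in every nonempty open set.*
- **(c)** *For each $T\in\mathcal T$ there is a nonzero $a\in\mathbb Q^d$ that $T$ shares with no $S\in\mathcal S$.*

*If $\mathcal S$ is finite, they are also equivalent to:*

- **(d)** *$S^p\neq T^q$ for all $S\in\mathcal S$, $T\in\mathcal T$ and $p,q\ge1$.*

For infinite $\mathcal S$ and $d\ge2$, condition (d) is not sufficient, in contrast with dimension one. Take $T=2I$, and let $\mathcal S$ consist of the $GL_d(\mathbb Z)$-conjugates of $\operatorname{diag}(2,3,\dots,3)$. Then (d) holds. But every rational $a$ satisfies $aS=2a$ for some $S\in\mathcal S$, so (c) fails.

Now let $X$ be a compact connected abelian group of finite dimension $d\geq 1$, for example a toroidal solenoid. Its dual is a subgroup $G\subseteq\mathbb Q^d$ of rank $d$. The surjective ergodic endomorphisms of $X$ correspond to the ergodic matrices $T$ with $GT\subseteq G$, acting by $(Tx)(b)=x(bT)$. These matrices need not be almost integer.

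**Theorem C.** *Let $\mathcal S,\mathcal T$ be nonempty sets of such endomorphisms, and let $\mathcal N(T)\subseteq X$ be the set of points whose $T$-orbit equidistributes for Haar measure. Then (a) and (c) are equivalent. If $\mathcal S$ is finite, they are equivalent to (d).*

### Method

The starting point is an idea from Sabitova's study of endomorphisms of toroidal solenoids [10, §4]. The behaviour of the powers of a matrix at one place singles out a sum of generalized eigenspaces. Anything rational that respects this subspace also respects its Galois conjugates and their intersections. Sabitova deduces, under suitable hypotheses, that an endomorphism is zero or nonsingular and automatically commutes with the defining matrix. A related commutation criterion appears in [6].

We use this idea to separate distant groups of digits in expansions to a matrix base (Lemma 3.1). An induction on the number of digits then shows that if an $S$-orbit often has few digits in base $T$, then powers of $S$ and $T$ agree on a prescribed subspace (Proposition 4.1). Commutation on that subspace is therefore a conclusion, and need not be assumed.

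The use of Riesz products in normality problems is due to Brown, Moran and Pearce [2]. We also use the Davenport–Erdős–LeVeque criterion [5], whose short proof is included. The only arithmetic inputs are two classical theorems.

- **Kronecker.** A nonzero algebraic integer whose complex conjugates all have modulus at most $1$ is a root of unity.
- **Skolem–Mahler–Lech.** The zero set of a linear recurrence sequence over $\mathbb Q$ is the union of a finite set and finitely many infinite arithmetic progressions.

**Conventions.** Elements of $\mathbb Q^d$ are rows. Linear maps on rows are written on the right, so $SL$ means first $S$ and then $L$.

## 2. Normality and shared vectors

Call an ergodic matrix *non-degenerate* if no quotient of two distinct eigenvalues is a root of unity. Every ergodic matrix has a non-degenerate positive power, and positive powers of a non-degenerate matrix are non-degenerate.

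**Lemma 2.1.** *Let $A$ be non-degenerate.*

1. *$\mathbb Q[A^q]=\mathbb Q[A]$ for every integer $q\ne0$.*
2. *If $L$ is a nonzero $\mathbb Q$-linear map on $W=b\,\mathbb Q[A]$, then $bA^nL\ne0$ for all but finitely many $n\ge0$.*

*Proof.* (1) We have $A^q\in\mathbb Q[A]$. Passing to $A^q$ keeps distinct eigenvalues distinct and preserves the sizes of Jordan blocks. So the two minimal polynomials have the same degree.

(2) We may assume that $L$ takes values in $\mathbb Q$. If there are infinitely many zeros, Skolem–Mahler–Lech gives $i\ge0$ and $q\ge1$ with $bA^{i+qn}L=0$ for all $n\ge0$. By (1), the vectors $bA^{i+qn}$ span $W$. Hence $L=0$. ∎

We treat Theorems B and C together. Fix a subgroup $G\subseteq\mathbb Q^d$ of rank $d$. Let $X$ be its compact group of characters, with Haar probability measure $dx$. Call an ergodic matrix $A$ *admissible* if the $A$-invariant group
$$G_A=\{b\in G: bA^n\in G\text{ for all }n\ge0\}$$
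has rank $d$. For admissible $A$, call $x\in X$ *$A$-normal* if
$$\frac1N\sum_{n=1}^Nx(bA^n)\to0\qquad\text{for all nonzero }b\in G_A .$$
Every $x\in X$ extends to a character of $\mathbb Q^d$, because the circle group is divisible.

**Lemma 2.2.** *Let $A$ be admissible, let $p\ge1$, and let $\chi$ be any character of $\mathbb Q^d$ extending $x$. Then $x$ is $A$-normal if and only if*
$$\frac1N\sum_{n=1}^N\chi(bA^{pn})\to0\qquad\text{for all nonzero }b\in\mathbb Q^d. \tag{1}$$

*Proof.* If (1) holds, apply it to $b,bA,\dots,bA^{p-1}$ to obtain normality.

Conversely, let $x$ be $A$-normal and let $b\ne0$. Choose an integer $t\geq 1$ with $tb\in G_A$. The group $t^{-1}G_A/G_A$ has at most $t^d$ elements, because finitely generated subgroups of $\mathbb Q^d$ are free of rank at most $d$. The orbit of $b$ under $A$ in this group is therefore eventually periodic. So there are $n_0,h\ge1$ with
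$$c_j=bA^{n_0}(A^{hj}-I)\in G_A\qquad(j\ge1).$$
Each $c_j$ is nonzero by ergodicity.

Let $\zeta^p=1$ and put $u_n=\zeta^n\chi(bA^n)$. For $n\ge n_0$,
$$u_{n+hj}\overline{u_n}=\zeta^{hj}x(c_jA^{n-n_0}),$$
and this sequence has mean zero. For each $k\geq 1$, the Cauchy–Schwarz inequality gives
$$\limsup_N\Big|\frac1N\sum_{n=1}^Nu_n\Big|^2\le\limsup_N\frac1N\sum_{n=1}^N\Big|\frac1k\sum_{j=1}^ku_{n+hj}\Big|^2=\frac1k .$$
So $(u_n)$ has mean zero. Averaging over $\zeta$ gives (1). ∎

In Theorem C we have $G_A=G$, and normality is equidistribution by Weyl's criterion.

In Theorem B take $G=\mathbb Z^d$. By Cayley–Hamilton, the nonnegative powers of an almost integer matrix have a common denominator. So ergodic almost integer matrices are admissible. Apply Lemma 2.2 to $\chi(b)=e^{2\pi ibx}$ for $x\in\mathbb R^d$. Since $G_A\subseteq\mathbb Z^d\subseteq\mathbb Q^d$, Weyl's criterion shows that $x\in\mathcal N(A)$ exactly when its image in $X=\mathbb R^d/\mathbb Z^d$ is $A$-normal. The same argument with $G=t\mathbb Z^d$ shows that $\mathcal N(A)$ is invariant under rational translations.

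From now on, $\mathcal S$ and $\mathcal T$ are nonempty sets of admissible matrices, and $Z$ is regarded as a subset of $X$.

**Lemma 2.3.** *Condition (a) implies (c).*

*Proof.* Suppose that $T$ shares every nonzero vector with some member of $\mathcal S$. Let $x$ be normal for every member of $\mathcal S$, and let $\chi$ extend $x$. We show that $x$ is $T$-normal.

Fix a non-degenerate power $U=T^k$. Given $a\neq0$, there are $S\in\mathcal S$ and $p,q\ge1$ with $aS^{pn}=aU^{qn}$ for all $n\geq 0$. Then $S^p$ and $U^q$ agree on the vectors $aU^{qn}$, which span $a\,\mathbb Q[U]$ by Lemma 2.1. Hence
$$aU^{i+qn}=(aU^i)S^{pn}\qquad(0\le i<q,\ n\ge0).$$
By Lemma 2.2 for $S$, the sequence $\chi(aU^n)$ has mean zero on each residue class modulo $q$. Thus $\chi(aT^{kn})$ has mean zero for every $a\ne0$. By Lemma 2.2 again, $x$ is $T$-normal. ∎

**Lemma 2.4.** *Condition (c) implies (d). The converse holds if $\mathcal S$ is finite.*

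*Proof.* If $S^p=T^q$, then every nonzero vector is shared. This gives the first assertion.

Suppose that $S,T$ have no common positive power. For rational $\rho>0$, let $V_\rho$ consist of $0$ and the vectors shared with some exponents satisfying $q/p=\rho$. Two pairs $(p,q)$ with the same ratio have a common multiple. So $V_\rho$ is a subspace, and one pair works for all of it. It is therefore a proper subspace.

If $V_\rho\ne0$, then $S^p$ and $T^q$ agree on a nonzero invariant subspace. So $\alpha^p=\beta^q$ for some eigenvalues $\alpha$ of $S$ and $\beta$ of $T$. Since $\beta$ is not a root of unity, the pair $(\alpha,\beta)$ determines $\rho$.

The vectors shared by $S$ and $T$ thus lie in at most $d^2$ proper subspaces. Finitely many proper subspaces cannot cover $\mathbb Q^d$. ∎

It remains to construct points of $Z$ under condition (c).

## 3. Eigenspaces defined by absolute values

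For each place $v$ of $\mathbb Q$, fix an extension $|\cdot|_v$ to $\overline{\mathbb Q}$ of the usual real or $p$-adic absolute value. Kronecker's theorem gives the following statement.

**(K)** If $\lambda\in\overline{\mathbb Q}^{\times}$ is not a root of unity, then $|\sigma\lambda|_v>1$ for some $v$ and some $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$.

The next proof adapts the argument of [10, §4].

**Lemma 3.1.** *Let $A$ be ergodic.*

1. *Let $\Omega\subset\mathbb Q^d$ be finite and let $s\ge1$. Suppose that, for every $N$, the vector $w\in\mathbb Q^d$ is a sum of at most $s$ vectors $\omega A^{-n}$ with $\omega\in\Omega$ and $n\ge N$. Then $w=0$.*
2. *Let $w_1,\dots,w_s\in\mathbb Q^d$ satisfy $\sum_cw_cA^{n_{i,c}}=0$ for all large $i$. Suppose that, whenever $c\ne c'$, the integer $n_{i,c}-n_{i,c'}$ tends to $+\infty$ or to $-\infty$. Then every $w_c$ is zero.*

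*Proof.* (1) For a set $\Lambda$ of eigenvalues of $A$, let $\mathcal X(\Lambda)\subseteq\overline{\mathbb Q}^d$ be the sum of the corresponding generalized eigenspaces. Then
$$\mathcal X(\Lambda)\cap\mathcal X(\Lambda')=\mathcal X(\Lambda\cap\Lambda'),\qquad\sigma\mathcal X(\Lambda)=\mathcal X(\sigma\Lambda).$$
Let $\Lambda_v$ be the set of eigenvalues with $|\lambda|_v\le1$. On the quotient by $\mathcal X(\Lambda_v)$, the maps $A^{-n}$ tend to zero with respect to $|\cdot|_v$. The hypothesis therefore gives $w\in\mathcal X(\Lambda_v)$.

Since $w$ is rational, it lies in every $\mathcal X(\sigma\Lambda_v)$. By (K), $\bigcap_{v,\sigma}\sigma\Lambda_v$ is empty. Hence $w=0$.

(2) Otherwise, among the $c$ with $w_c\ne0$, take the one for which $n_{i,c}$ is eventually largest. Multiply the relation by $A^{-n_{i,c}}$. Part (1) gives $w_c=0$, a contradiction. ∎

For $\xi\in\mathbb Q^d$ put $\|\xi\|=\max_v\max_j|\xi_j|_v$. This function satisfies the triangle inequality and equals the supremum norm on $\mathbb Z^d$. For each rational matrix $A$ there is a constant $C_A$ with $\|\xi A\|\le C_A\|\xi\|$.

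Let $A$ be ergodic, let $b\ne0$, and let $\lambda$ be an eigenvalue of $A$ on $b\,\mathbb Q[A]$. The map $bP(A)\mapsto P(\lambda)$ is well defined and $\mathbb Q$-linear. It is therefore the restriction of $\xi\mapsto\xi u$ for some column $u\in\overline{\mathbb Q}^d$. So for each $v$ there is $c>0$ with
$$\|bP(A)\|\ge c\,|P(\lambda)|_v\qquad\text{for all }P\in\mathbb Q[z,z^{-1}]. \tag{2}$$
The set of eigenvalues on $b\,\mathbb Q[A]$ is Galois stable. By (K), we can choose $\lambda$ and $v$ with $|\lambda|_v>1$.

Let $B\ge4$. Call $U$ a *$B$-base* if it is non-degenerate and each of its eigenvalues has a conjugate $\lambda$ with $|\lambda|_v>B$ for some $v$. By (K), every ergodic matrix has a positive power that is a $B$-base.

A *digit polynomial* is a Laurent polynomial $P$ with coefficients in $\{0,\pm1,\pm2\}$. Its *weight* $\operatorname{wt}P$ is the number of nonzero coefficients. Its degree is the largest exponent that occurs.

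**Lemma 3.2.** *Let $U$ be a $B$-base, let $a\ne0$, and let $P$ be a nonzero digit polynomial.*

1. *$aP(U)\,\mathbb Q[U^q]=a\,\mathbb Q[U]$ for every integer $q\ne0$. In particular $aP(U)\ne0$.*
2. *$\|aP(U)\|>2B^{\deg P}$ whenever $\deg P$ exceeds a bound depending only on $a,U,B$.*

*Proof.* If $|\lambda|_v>4$, then
$$|P(\lambda)|_v\ge\tfrac13|\lambda|_v^{\deg P}. \tag{3}$$
At the real place this follows from $1-2\sum_{j\ge1}4^{-j}=\frac13$. At a finite place, the leading coefficient has absolute value at least $\frac12$, and the leading term strictly dominates all the others.

By (3) and Galois conjugation, $P$ vanishes at no eigenvalue of $U$. So $P(U)$ is a unit of $\mathbb Q[U]$, and part (1) follows from Lemma 2.1. For part (2), use inequalities (2) and (3) with an eigenvalue on $a\,\mathbb Q[U]$ and a place such that $|\lambda|_v>B$. ∎

## 4. Orbits with few digits

Fix a $B$-base $U$ and a nonzero $a\in\mathbb Q^d$. Put $V=a\,\mathbb Q[U]$ and
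$$D_r=\{aP(U):P\text{ is a digit polynomial with }\operatorname{wt}P\le r\}.$$
Let $D_r^+\subseteq D_r$ be the set obtained by allowing only nonnegative exponents.

**Proposition 4.1.** *Let $S$ be ergodic and let $b\in\mathbb Q^d$ be nonzero. If $\{m\ge0:bS^m\in D_r^+\}$ has positive upper density for some $r$, then $a$ is shared by $S$ and $U$.*

*Proof.* Choose $e$ such that $S^e$ is non-degenerate. The given set has positive upper density in some residue class $i$ modulo $e$. Replacing $(S,b)$ by $(S^e,bS^i)$, we may assume that $S$ is non-degenerate.

Put $W=b\,\mathbb Q[S]$. Lemma 2.1(2), applied to the map $W\to\mathbb Q^d/V$, shows that $W\subseteq V$.

Call a linear map $L:W\to V$ *$r$-sparse* if $\{m\geq 0:bS^mL\in D_r\}$ has positive upper density. Call a linear map $J:W\to V$ an *intertwiner* if it is **bijective** and $S^pJ=JU^q$ for some integers $p\ge1$ and $q\ne0$.

**Claim.** *Every $r$-sparse map is a finite, possibly empty, sum of intertwiners.*

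We use induction on $r$. A $0$-sparse map is zero by Lemma 2.1(2). Let $r\geq 1$, let $L\ne0$ be $r$-sparse, and put $E=\{m\geq 0:bS^mL\in D_r\}$.

*Step 1: a recurring pattern in $E$.* Fix $\delta>0$ smaller than the upper density of $E$. For every $i\geq 1$ there is $m_i\ge i$ with
$$|E\cap[m_i,m_i+n)|\ge\delta n\qquad(1\le n\le i).$$
Otherwise $[i,\infty)$ could be cut into intervals of length at most $i$, in each of which $E$ has proportion less than $\delta$.

Pass to a subsequence along which $m_i$ is strictly increasing and, for every $h\ge0$, the truth of $m_i+h\in E$ is eventually independent of $i$. Let $H$ be the set of $h\geq 0$ for which it is eventually true. Then $|H\cap[0,n)|\ge\delta n$ for all $n$. By Lemma 2.1(2), the vectors $bS^h$ with $h\in H$ span $W$.

*Step 2: clusters of digits.* For $h\in H$ and large $i$, choose an expansion of $bS^{m_i+h}L$ of weight at most $r$. By a diagonal argument, pass to a subsequence with the following two properties.

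- For each $h\in H$ and all large $i$,
$$bS^{m_i+h}L=\sum_{t=1}^{r_h}e_{h,t}\,aU^{n_i(h,t)}.$$
Here $r_h\le r$ and $e_{h,t}\in\{\pm1,\pm2\}$ do not depend on $i$, and the $r_h$ exponents are distinct.
- For any two labels $(h,t)$ and $(h',t')$, the difference $n_i(h,t)-n_i(h',t')$ is eventually constant, or tends to $+\infty$, or tends to $-\infty$.

Call two labels equivalent if this difference is eventually constant. Call the equivalence classes *clusters*. Choose one label in each cluster $c$, and denote its exponent by $n_{i,c}$. Grouping terms gives, for each $h\in H$ and all large $i$,
$$bS^{m_i+h}L=\sum_c y_{c,h}U^{n_{i,c}},\qquad y_{c,h}=aQ_{c,h}(U). \tag{4}$$
The $Q_{c,h}$ are digit polynomials independent of $i$, and
$$\sum_c\operatorname{wt}Q_{c,h}\le r. \tag{5}$$

*Step 3: each cluster defines a linear map.* Suppose that $\sum_{h\in H}\alpha_hbS^h=0$ is a finite rational relation. Apply $S^{m_i}L$ and use (4). For large $i$,
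$$\sum_c\Big(\sum_h\alpha_hy_{c,h}\Big)U^{n_{i,c}}=0 .$$
Only finitely many clusters occur here. By Lemma 3.1(2), every inner sum vanishes. Hence there are linear maps $L_c:W\to V$ with
$$bS^hL_c=y_{c,h}\qquad(h\in H).$$

Each cluster contains a label, so some $Q_{c,h}$ is nonzero. By Lemma 3.2(1), $L_c\ne0$. By Lemma 2.1(2), it follows that for each $c$,
$$Q_{c,h}\ne0\quad\text{for all but finitely many }h\in H. \tag{6}$$
By (5) and (6), there are at most $r$ clusters. Apply (4) to a basis of $W$ chosen among the vectors $bS^h$, $h\in H$. This gives
$$S^{m_i}L=\sum_cL_cU^{n_{i,c}}\qquad\text{for all large }i. \tag{7}$$
Since $L\neq0$, there is at least one cluster.

*Step 4: the induction.* Suppose there are at least two clusters. By (5) and (6), each $L_c$ is $(r-1)$-sparse, and so is a sum of intertwiners. If $J$ is an intertwiner, then so is $S^{-m}JU^n$. Thus (7) expresses $L$ as a sum of intertwiners.

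Suppose there is just one cluster. Comparing (7) for two large values of $i$ gives $S^pL=LU^q$ with $p\ge1$ and $q\in\mathbb Z$. Since $S^p-I$ is invertible on $W$ and $L\ne0$, we have $q\ne0$. The image of $L$ is $U^q$-invariant, and by Lemma 2.1(2) it contains a nonzero element of $D_r$. By Lemma 3.2(1), the image is all of $V$. Since $\dim W\le\dim V$, the map $L$ is bijective. So $L$ is an intertwiner. This proves the Claim.

*Step 5: conclusion.* The inclusion $W\to V$ is nonzero and $r$-sparse. By the Claim, $W=V$, and the identity of $V$ is a sum of intertwiners $J_k$. Passing to a common multiple of their exponents $p$, write $S^pJ_k=J_kU^{q_k}$.

The maps $U^{q_k}|_V$ are all similar to $S^p|_V$. Choose $v$ such that some eigenvalue of $U|_V$ has $|\lambda|_v>1$. The maximum of $\big|\log|\lambda|_v\big|$ over the eigenvalues is a similarity invariant. It is positive for $U|_V$, and passing to $U^{q_k}$ multiplies it by $|q_k|$. Hence all $|q_k|$ equal one integer $q\ge1$. Grouping by sign gives
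$$I_V=J^++J^-,\qquad S^pJ^{\pm}=J^\pm U^{\pm q}.$$

Choose $b'=bS^{m}\in D_r^+$ such that $b'S^{pj}\in D_r^+$ for infinitely many $j\geq 0$. Put $y^\pm=b'J^\pm$. Then
$$b'S^{pj}=y^+U^{qj}+y^-U^{-qj}\qquad(j\ge0).$$
For infinitely many $j$, the vector $y^-=b'S^{pj}U^{qj}-y^+U^{2qj}$ is therefore a sum of at most $r+1$ vectors $\omega U^n$, with $n\ge qj$ and $\omega\in\{\pm a,\pm2a,-y^+\}$. Lemma 3.1(1), applied to $U^{-1}$, gives $y^-=0$.

Thus $b'S^{pj}=b'U^{qj}$ for all $j\ge0$. Since $b'$ is a nonzero element of $D_r$, these vectors span $V$ by Lemma 3.2(1). So $S^p=U^q$ on the invariant subspace $V$, which contains $a$. ∎

## 5. Riesz products

For a trigonometric polynomial $F$ on $X$, write $\widehat F(\xi)=\int F(x)\overline{x(\xi)}\,dx$, and similarly for measures. The *frequencies* of $F$ are the $\xi\in G$ with $\widehat F(\xi)\neq 0$.

Let $U$ be a $B$-base, and let $a\ne0$ satisfy $aU^j\in G$ for all $j\ge0$. Put
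$$R_M(x)=\prod_{M<j\le2M}\big(1+\operatorname{Re}x(aU^j)\big)\ge0 .$$
Expanding the product gives the frequencies $aP(U)$, where $P$ has coefficients in $\{0,\pm1\}$ and exponents in $(M,2M]$. The difference of two such polynomials is a digit polynomial. By Lemma 3.2(1), these frequencies are distinct, so
$$\widehat R_M(aP(U))=2^{-\operatorname{wt}P},\qquad\int R_M\,dx=1,\qquad\sum_\xi\widehat R_M(\xi)=2^M. \tag{8}$$
By Lemma 3.2(2) and the triangle inequality, there is a constant $C$ such that, for large $M$, any two distinct frequencies $\xi,\xi'$ of $R_M$ satisfy
$$\|\xi-\xi'\|>2B^M,\qquad\|\xi\|\le C^M. \tag{9}$$

For admissible $S$ and nonzero $b\in G_S$, define
$$\tau_N(x)=\frac1N\sum_{n=1}^Nx(bS^n),\qquad\Phi(x)=\Phi_{S,b}(x)=\sum_{N\ge1}\frac{|\tau_N(x)|^2}N .$$
The vectors $bS^n$ are distinct, so $\int\Phi\,dx=\sum N^{-2}<\infty$. As in [5],
$$\Phi(x)<\infty\quad\Longrightarrow\quad\tau_N(x)\to0. \tag{10}$$
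Indeed, if $|\tau_N(x)|\ge\varepsilon$, then $|\tau_{N'}(x)|\ge\varepsilon/2$ for $N\le N'\le(1+\varepsilon/4)N$. These terms contribute at least $(\varepsilon^2/4)\log(1+\varepsilon/4)$ to the series. In a convergent series this can happen for only finitely many $N$.

**Lemma 5.1.** *Suppose that $a$ is not shared by $S$ and $U$. For every trigonometric polynomial $F\ge0$,*
$$\limsup_{M\to\infty}\int\Phi FR_M\,dx\le\int\Phi F\,dx .$$

*Proof.* Let $Y_r$ be the set of pairs $(m,n)$ with $1\le n<m$ such that $bS^m-bS^n=aP(U)$ for some $P\in\mathbb Z[z]$ with coefficients in $\{0,\pm1\}$ and weight at most $r$. We first show that
$$|Y_r\cap[1,N]^2|=o(N^2). \tag{11}$$

For $h\ge1$, the vector $b(S^h-I)$ is nonzero. By Proposition 4.1, the set
$$E_h=\{m:b(S^h-I)S^m\in D_{2r}^+\}$$
has density zero. If $(m,n)$ and $(m+h,n)$ both lie in $Y_r$, subtraction gives $m\in E_h$. Fix $k\geq 1$. For each $n$, the integers $m\notin E_1\cup\dots\cup E_k$ with $(m,n)\in Y_r$ are therefore more than $k$ apart. The count in (11) is thus at most $N^2/k+o(N^2)$. Since $k$ is arbitrary, (11) follows.

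Next apply (2) to $S$ and $P=z^m-z^n$, with $\theta=|\lambda|_v>1$. Since $|\lambda^m-\lambda^n|_v\ge\theta^m-\theta^{m-1}$, there are positive constants $c_1,C_1$ with
$$c_1\theta^m\le\|bS^m-bS^n\|\le C_1^m\qquad(1\le n<m).$$
Compare this with (9), taking $\xi'=0$. There is a constant $K$ such that, for large $M$,
$$n<m,\quad\widehat R_M(bS^m-bS^n)\ne0\quad\Longrightarrow\quad M/K\le m\le KM .$$
Using (8) and $\sum_{N\ge m}N^{-3}\le2m^{-2}$, we obtain
$$\begin{aligned}0\le\int\Phi R_M\,dx-\int\Phi\,dx&=2\sum_{1\le n<m}\widehat R_M(bS^m-bS^n)\sum_{N\ge m}N^{-3}\\&\le\frac{4K^2}{M^2}\Big(|Y_r\cap[1,KM]^2|+2^{-r}K^2M^2\Big).\end{aligned}$$
Let $M\to\infty$ and then $r\to\infty$. By (11), $\int\Phi R_M\,dx\to\int\Phi\,dx$.

Finally, let $\Phi^{[k]}$ be the $k$th partial sum of $\Phi$. It is a trigonometric polynomial. For large $M$, (9) shows that multiplication by $R_M$ changes neither $\int\Phi^{[k]}dx$ nor $\int\Phi^{[k]}F\,dx$. Hence
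$$\int\Phi FR_M\,dx\le\int\Phi F\,dx+(\sup F)\Big(\int\Phi R_M\,dx-\int\Phi^{[k]}dx\Big).$$
Let $M\to\infty$ and then $k\to\infty$. ∎

## 6. Proof of the theorems

Assume (c), and fix $B\ge4$. For each $T\in\mathcal T$, choose a positive power $U_T$ that is a $B$-base. Choose also a nonzero $a_T$ that $T$ shares with no member of $\mathcal S$. After multiplying by an integer, we may assume $a_T\in G_T$. Then $U_T$ also shares $a_T$ with no member of $\mathcal S$.

All the sets involved are countable. List the functions $\Phi_{S,b}$, for $S\in\mathcal S$ and nonzero $b\in G_S$, as $\Phi_1,\Phi_2,\dots$. Choose a sequence $T_1,T_2,\dots$ in $\mathcal T$ in which every member occurs infinitely often. Write $U_l=U_{T_l}$ and $a_l=a_{T_l}$.

### The measure

Put $F_0=1$ and $M_0=1$. Inductively set $F_l=F_{l-1}R^{(l)}$, where $R^{(l)}$ is the product $R_{M_l}$ formed from $U_l$ and $a_l$. Choose $M_l\ge2M_{l-1}$ so large that:

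- (9) holds for $R^{(l)}$;
- every frequency $\eta$ of $F_{l-1}$ has $\|\eta\|\le B^{M_l}$;
- $\int\Phi_iF_l\,dx\le\int\Phi_iF_{l-1}\,dx+2^{-l}$ for all $i\le l$.

The last condition can be met by Lemma 5.1.

By the first two conditions, the sums $\eta+\xi$ are distinct as $\eta$ and $\xi$ run over the frequencies of $F_{l-1}$ and $R^{(l)}$. Thus
$$\widehat F_l(\eta+\xi)=\widehat F_{l-1}(\eta)\,\widehat{R^{(l)}}(\xi),\qquad\text{and}\qquad\|\eta+\xi\|>B^{M_l}\ \text{ if }\xi\ne0. \tag{12}$$
So each $F_l$ is a probability density, and each Fourier coefficient is eventually constant in $l$. The measures $F_l\,dx$ therefore converge weakly to a probability measure $\mu$. By (12), $\widehat\mu$ agrees with $\widehat{R^{(l)}}$ on the frequencies of $R^{(l)}$.

### Almost every point is normal for every $S\in\mathcal S$

For all $i$ and $k$,
$$\int\Phi_i^{[k]}d\mu=\lim_l\int\Phi_i^{[k]}F_l\,dx\le\int\Phi_iF_i\,dx+1 .$$
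The right side is finite because $F_i$ is bounded. By monotone convergence, every $\Phi_i$ is finite $\mu$-almost everywhere. Now apply (10).

### Almost every point is normal for no $T\in\mathcal T$

Put
$$g_l(x)=\frac1{M_l}\sum_{M_l<j\le2M_l}x(a_lU_l^j).$$
For distinct $j,j'\in(M_l,2M_l]$, equation (8) gives
$$\widehat\mu(\pm a_lU_l^j)=\tfrac12,\qquad\widehat\mu(a_lU_l^j-a_lU_l^{j'})=\tfrac14 .$$
Consequently
$$\int\big|g_l-\tfrac12\big|^2d\mu=\frac3{4M_l}.$$
These numbers are summable, so $g_l\to\frac12$ almost everywhere. If $x$ is $T$-normal, however, Lemma 2.2 gives $g_l(x)\to0$ along the infinitely many $l$ with $T_l=T$.

We have shown that $\mu(Z)=1$. So (c) implies (a). With Lemmas 2.3 and 2.4, this proves Theorem C and all of Theorem B except the dimension statement.

### Hausdorff dimension

Let $G=\mathbb Z^d$ and put $\varepsilon=\log4/\log B$. Given an integer $N\geq B^{M_1}$, let $l$ be the largest index with $B^{M_l}\le N$. By (8) and (12),
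$$\sum_{\|\xi\|\le N}|\widehat\mu(\xi)|\le\sum_\xi\widehat F_l(\xi)=2^{M_1+\dots+M_l}\le4^{M_l}\le N^{\varepsilon}.$$

The product of $d$ Fejér kernels of order $N$ is nonnegative. Its Fourier coefficients lie in $[0,1]$ and vanish for $\|\xi\|>N$. It is at least $(4N/\pi^2)^d$ on the cube of side $1/N$ centred at $0$. Integrating its translates against $\mu$ gives
$$\mu(Q)\le(\pi^2/4)^dN^{-(d-\varepsilon)}$$
for every cube $Q$ of side $1/N$. By the mass distribution principle, $\dim_HZ\ge d-\varepsilon$. The set $Z$ does not depend on $B$, so letting $B\to\infty$ gives $\dim_HZ=d$.

Finally, $Z$ is invariant under rational translations, and countably many rational translates of any nonempty open set cover $\mathbb R^d$. So $Z$ has dimension $d$ in every such set. Thus (c) implies (b), and (b) clearly implies (a). This completes the proof of Theorem B, and hence of Theorem A. ∎
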